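\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ed}{\mathsf e}
\newcommand{\tp}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Void percolation and giant cycles of the Boolean model\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the topology of the set left vacant by a Poisson process of balls as the dimension $d$ tends to infinity. We show that its giant $k$-cycles disappear at density $(\ph_*+o(1))d$ whenever $(\log d)^{30}\le k=o(d)$, and we give a variational formula for $\ph_*$. The same constant bounds the void percolation threshold from below, which raises the known bound from $d/2$ to $3.18\,d$. All these thresholds lie above the mean-field glass transition and beyond the last zero of the mean Euler characteristic.
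\end{abstract}

\section{Introduction}

This paper locates, in the limit of high dimension, the density at which the space between randomly placed balls stops carrying extended surfaces. The case of extended curves is void percolation. It governs localization in the random Lorentz gas and goes back to Hauge and Cohen \cite{HC69}; see \cite{CM26} for its history.

Here is the model. Let $\mathcal P$ be a homogeneous Poisson process on $\R^d$, or on the torus $\T=(\R/\ell\mathbb Z)^d$. Put a closed ball of radius $\sqrt d$ around each point, and let $\mathcal V$ be the complement of their union. The only parameter is the mean number $\Phi$ of points of $\mathcal P$ in one ball. The void percolation threshold is
\[
\Phi_{\rm p}(d)=\sup\{\Phi:\ \Pp(0\text{ lies in an unbounded component of }\mathcal V\subset\R^d)>0\}.
\]
On the torus, a \emph{giant $k$-cycle} is a cycle in $\mathcal V$ with nonzero image under the map $i_k:H_k(\mathcal V)\to H_k(\T)$. Homology is taken over any fixed field. For $1\le k<d$ set
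\begin{align*}
\Phi_k^-(d)&=\sup\{\Phi:\ \lim_{\ell\to\infty}\Pp(i_k\text{ is onto})=1\},&
\Phi_k^+(d)&=\inf\{\Phi:\ \lim_{\ell\to\infty}\Pp(i_k=0)=1\}.
\end{align*}
By monotonicity $\Phi_k^-\le\Phi_k^+$. By duality, these are also the densities at which giant $(d-k)$-cycles appear in the union of the balls.

\subsection{Previous results}

Penrose \cite{Pe96} proved that the union of the balls starts to percolate at $\Phi\sim2^{-d}$. The vacant set has proved harder. Its order of magnitude was found only recently, by Charbonneau and Michelen \cite{CM26}, who showed that $d/2\le\Phi_{\rm p}(d)\le5d$ for large $d$ and conjectured that $\Phi_{\rm p}(d)/d$ converges.

The constant matters in the theory of glasses. Mean-field theory predicts that a tracer moving in $\mathcal V$ becomes caged at $\Phi_{\rm d}\approx2.40\,d$. Biroli et al.\ \cite{B+21} argued that the cages are still connected to each other at that density, that is, $\Phi_{\rm p}>\Phi_{\rm d}$. Simulations for $d\le9$ extrapolate to $\Phi_{\rm p}\approx3.4\,d$ \cite{B+21,CCHY21}. The bounds of \cite{CM26} do not decide this question.

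Giant cycles were introduced by Bobrowski and Skraba \cite{BS20,BS22}, who showed that in each fixed dimension they form at densities bounded away from $0$ and $\infty$. Lattice versions are studied in \cite{DKS20}. A long-standing rule of thumb places percolation thresholds near the zeros of the mean Euler characteristic \cite{MW91,NMW08}, the last zero serving as the estimate of $\Phi_{\rm p}$. In \cite{BS20} this rule was extended to all $k$ and supported by simulations in low dimensions. To our knowledge, the location of the thresholds $\Phi_k^\pm$ on the scale $d$ was not known, nor whether the rule becomes exact as $d\to\infty$. We answer both questions for $(\log d)^{30}\le k=o(d)$.

Our method comes from the study of random landscapes. Writing a conditioned Hessian as an invariant random matrix plus a scalar is the basic step of complexity computations \cite{Fy04,ABC13}. Moving in small orthogonal steps along extreme eigenvectors of the Hessian is due to Subag \cite{Su21}. Control problems closely related to ours describe the reach of efficient algorithms for spin glasses \cite{EMS21} and for perceptron models \cite{MZ24,HSS26}. Here such a problem turns out to describe a purely topological threshold.

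\subsection{Main results}

For $\la>0$ and $a\ge0$ let $f_\la(a)=\la a/(\la+a)$. Primes denote derivatives in the space variable. A \emph{certificate on $[0,T]$} is a pair $(V,\la)$, where $\la:[0,T]\to(0,\infty)$ is continuous and $V(s,h)$ is a smooth function on $[0,T]\times\R$. We require that $V$ is convex and $1$-Lipschitz in $h$, that it vanishes for $h$ beyond some constant, and that
\begin{equation}\label{eq:hj}
\partial_sV\le V'+f_{\la(s)}(V''),\qquad V(0,h)=0\ \text{ for }h\ge0.
\end{equation}
Taking the supremum over certificates on $[0,T]$, define
\[
E_T(\ph)=\sup\Big\{\ph\int_\R V(T,h)e^h\,\dd h-\int_0^T\la(s)\,\dd s\Big\},\qquad
\ph_*=\sup\Big\{\ph:\ \inf_{T>0}E_T(\ph)=0\Big\}.
\]
The function $E_T$ is nonnegative and nondecreasing.

\begin{theorem}\label{th:void}
We have
\[
\liminf_{d\to\infty}\frac{\Phi_{\rm p}(d)}d\ \ge\ \ph_*\ \ge\ \frac{2\log2}{(2\log2-1)(4\log2-\pi^2/6)}=3.182\ldots
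\]
\end{theorem}

In particular $\Phi_{\rm p}>\Phi_{\rm d}$ for large $d$. Together with \cite{CM26}, the theorem also gives $\ph_*\le5$. Our main result says that $\ph_*$ is the exact constant for giant cycles.

\begin{theorem}\label{th:main}
\textup{(i)} If $\ph<\ph_*$, there is $c>0$ such that $\Phi_k^-(d)\ge\ph d$ for all large $d$ and all $1\le k\le cd$.

\textup{(ii)} If $\ph>\ph_*$, then $\Phi_k^+(d)\le\ph d$ for all large $d$ and all $(\log d)^{30}\le k<d$.

Consequently, if $(\log d)^{30}\le k=o(d)$, then
\[
\lim_{d\to\infty}\frac{\Phi_k^-(d)}d=\lim_{d\to\infty}\frac{\Phi_k^+(d)}d=\ph_*.
\]
\end{theorem}

Let $\bar\chi_d(\Phi)$ be the mean Euler characteristic per unit volume of the union of the balls.

\begin{theorem}\label{th:euler}
For all large $d$, the function $\bar\chi_d$ has no zero in $[3.15\,d,\infty)$.
\end{theorem}

Thus the Euler characteristic rule is not asymptotically exact. The threshold $\Phi_{\rm p}$, and a positive fraction of all the $\Phi_k^\pm$, exceed every zero by at least $0.03\,d$.

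\begin{remark}
We do not prove the conjecture of \cite{CM26} that $\Phi_{\rm p}(d)/d$ converges. Our upper bound sets aside a polylogarithmic number of Hessian eigenvalues, which is not possible for $k=1$. We do not know whether $\Phi_{\rm p}(d)/d\to\ph_*$.
\end{remark}

We briefly describe the proof. The \emph{gap} between $x$ and a center $X$ is
\[
h_X(x)=\tfrac12(|x-X|^2-d),
\]
and $x\in\mathcal V$ if and only if all gaps are positive. Given the gaps, the Hessian of $\sum_XV(h_X(x))$ is a weighted Wishart matrix plus a scalar. Outside rare regions, very few of its eigenvalues lie below an explicit edge, while linearly many lie just above it. We use the latter directions to push a cycle of small dimension into $\mathcal V$. We use the former fact, and the same deformation lemma, to push a cycle of small codimension into the union of the balls. The second deformation needs a certificate, and the first needs a moving upper barrier for the distribution of gaps. A minimax argument shows that one of the two exists at every $\ph\ne\ph_*$.

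Section \ref{se:pre} contains basic facts on certificates and the explicit bound on $\ph_*$. The random matrix estimates are in Section \ref{se:rmt}. Section \ref{se:reg} makes them uniform in space and proves the deformation lemma. Theorems \ref{th:void} and \ref{th:main} are proved in Section \ref{se:proof}. The minimax argument and the proof of Theorem \ref{th:euler} are in the appendices.

\section{Preliminary facts and the lower bound on $\ph_*$}\label{se:pre}

Constants $c,C$ may depend on fixed parameters, but not on $d$. Eigenvalues are ordered as $\mu_1\le\mu_2\le\cdots$. We put
\[
L=10\log\log d,\qquad N=(\log d)^{11},\qquad m=\lfloor(\log d)^{29}\rfloor .
\]
We have $f_\la(a)=\min_\sigma[a\sigma^2+\la(1-\sigma)^2]$. Hence $f_\la(a)$ is jointly concave and $1$-homogeneous in $(\la,a)$, increasing and $1$-Lipschitz in $a$, and at most $\min(a,\la)$. Moreover
\begin{equation}\label{eq:fs}
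f_\la(a)\le a\sigma^2+\la(1-\sigma)_+^2\qquad(\sigma\ge0).
\end{equation}
For a measure $\nu$ on $\R$, a function $w\ge0$ and $b>0$, define
\[
\ed_b(\nu,w)=\sup_{\la>0}\Big[\int f_\la(w)\,\dd\nu-b\la\Big]\ge0 .
\]

Three facts about certificates will be used. First, $\partial_sV\le V'+V''$ and $V(0,h)\le h_-$. The maximum principle gives, for every $\beta>0$,
\begin{equation}\label{eq:max}
0\le V(s,h)\le\beta^{-1}e^{-\beta h+(\beta^2-\beta)s}.
\end{equation}
Second, let $\Gamma$ be smooth and convex with $0\le\Gamma'\le1$. If a convex $V$ satisfies the differential inequality in \eqref{eq:hj}, then so does $\Gamma(V)$, because
\begin{equation}\label{eq:Gamma}
\Gamma'(V)f_\la(V'')\le f_\la(\Gamma'(V)V'')\le f_\la(\Gamma(V)'').
\end{equation}
Third, by concavity, the inequality is preserved when we average translates of $V$ in $h$.

\begin{proposition}\label{pr:num}
The second inequality in Theorem \ref{th:void} holds.
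\end{proposition}

\begin{proof}
For $0<v\le1$ let
\[
\gamma(v)=\int_0^v\frac{(1-\sqrt{\xi/v})^2}{(1-\xi)^2}\,\dd\xi=\sum_{n\ge1}\frac{v^n}{(n+1)(2n+1)},\qquad
\alpha=\frac1{\gamma(1)}=\frac1{2\log2-1}.
\]
Define $v=v(s)$ by $s=\int_0^vr\,\dd\log(1+\gamma(r))$. It increases from $0$ to $1$ as $s$ goes from $0$ to
\[
\tau=\log(1+1/\alpha)-\int_0^1\log(1+\gamma(r))\,\dd r .
\]
Set $v(s)=1$ for $s\ge\tau$. With $a(s)=-\min(s,\tau)$ and $\rho(s)=(1+\alpha)/(1+\gamma(v))$, let
\[
M(s,u)=\big[\rho(e^{u-a}-1)-\alpha(u-a)\big]\mathbf 1_{u>a},\qquad
\nu_s=M''=(\rho-\alpha)\delta_a+\rho e^{u-a}\mathbf 1_{u>a}\dd u .
\]
For $s<\tau$ we have $\partial_s\rho=-\rho/v$, and for $s>\tau$ we have $\rho=\alpha$. In both cases $(M'-\partial_sM)\,\dd u=\sigma^2\nu_s$, where $\sigma^2=(1-e^{a-u})/v$. The substitution $\xi=1-e^{a-u}$ gives
\[
\int(1-\sigma)_+^2\,\dd\nu_s=\rho-\alpha+\rho\gamma(v)=1 .
\]

Let $(V,\la)$ be a certificate on $[0,T]$ with $T>\tau$, and put $I(s)=\int V\dd\nu_s=\int V''M\,\dd u$. Then $I(0+)=0$. Since $\int V'\dd\nu_s=-\int V''M'\dd u$, we get from \eqref{eq:hj} and \eqref{eq:fs} that
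\[
\frac{\dd I}{\dd s}\le\int\big(f_\la(V'')-\sigma^2V''\big)\,\dd\nu_s\le\la(s).
\]
Now $\nu_T=\ph_0e^u\mathbf 1_{u>-\tau}\dd u$ with $\ph_0=\alpha e^\tau$. Bounding the contribution of $u\le-\tau$ by \eqref{eq:max} with $\beta=1/2$, we obtain $E_T(\ph_0)\le4\ph_0e^{-T/4}$. By Jensen's inequality,
\[
\ph_*\ge\ph_0=(1+\alpha)\exp\Big(-\int_0^1\log(1+\gamma)\Big)\ge\frac{1+\alpha}{1+\int_0^1\gamma}.
\]
Finally, $1+\int_0^1\gamma=\sum_{n\ge0}(n+1)^{-2}(2n+1)^{-1}=4\log2-\pi^2/6$.
\end{proof}

\section{Conditional spectrum of the Hessian}\label{se:rmt}

Given the gaps at a fixed point, the directions of the centers are independent and uniform. So let $\theta_1,\dots,\theta_n$ be independent uniform unit vectors in $\R^d$, with $n\le dN$, and let $\Theta$ be the matrix with these rows. For $a\in[0,\infty)^n$ put
\[
S(a)=\sum_ia_i\theta_i\theta_i^\tp,\qquad D=\operatorname{diag}(\sqrt{a_i}),\qquad
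\ed_b(a)=\sup_{\la>0}\Big[\frac1d\sum_if_\la(a_i)-b\la\Big].
\]
We use concentration on products of spheres \cite{Le01}: a function of $\Theta$ that is $1$-Lipschitz for the Frobenius norm differs from its median by more than $r$ with probability at most $Ce^{-cdr^2}$.

In the next two lemmas $\eps\in(0,1)$ is fixed and $a\in[0,1/\eps]^n$. We write $S^E$ for the compression of $S(a)$ to a deterministic subspace $E$ of dimension $\beta d$, where $\beta\ge\eps$. All estimates are uniform in $n$, $a$ and $E$.

\begin{lemma}\label{le:gordon}
With probability $1-o(1)$ we have $\mu_1(S^E)\ge\ed_\beta(a)-d^{-1/4}$.
\end{lemma}

\begin{proof}
Write $\theta_i=g_i/|g_i|$ with $g_i$ standard Gaussian, and let the rows of $G$ be the projections of the $g_i$ on $E$. Let $\xi\in\R^n$ and $\zeta\in E$ be independent standard Gaussian vectors. Gordon's min--max inequality \cite{Go88,TOH15} gives $\Pp(\min_{|v|=1}|DGv|<r)\le2\Pp(Y\le r)$, where
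\[
Y=\max_{|u|\le1}\big(\xi\cdot Du-|Du||\zeta|\big)=\min_{|y|\le|\zeta|}|D(\xi-y)| .
\]
For every $\la>0$ we have $Y^2\ge\sum_if_\la(a_i)\xi_i^2-\la|\zeta|^2$. Choose $\la\le CN$ that attains $\ed_\beta(a)$ up to $1/d$. By Chebyshev's inequality, $Y^2/d\ge\ed_\beta(a)-d^{-1/3}$ with probability $1-o(1)$. Also $\ed_\beta(a)\le CN$, and $\max_i|g_i|^2\le d+d^{2/3}$ with probability $1-o(1)$. The claim follows.
\end{proof}

The next lemma is a version of the Marchenko--Pastur law and its edge \cite{MP67,SC95} that is uniform in $n/d$.

\begin{lemma}\label{le:bulk}
Suppose in addition that $\sum_if_1(a_i)^2\le(\beta-\eps)d$. Then the supremum defining $\ed_\beta(a)$ may be restricted to $\la\le1$. There is $c=c(\eps)>0$ such that for large $d$, with probability at least $1-e^{-d^{3/2}}$, the matrix $S^E$ has at least $cd$ eigenvalues not exceeding $\ed_\beta(a)+2\eps$.
\end{lemma}

\begin{proof}
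The first claim holds by concavity, since $\partial_\la f_\la(a)=f_1(a)^2$ at $\la=1$. With $\kappa=d^{-1}\sum_if_1(a_i)$, it follows that $-1\le\ed_\beta(a)-\kappa\le0$.

We claim that for some $c>0$ and all large $d$, with probability more than $1/2$, at least $2cd$ eigenvalues are at most $\ed_\beta(a)+\eps$. Otherwise there is a sequence of instances with $d\to\infty$ in which this number is $o(d)$ with probability at least $1/2$. Pass to a subsequence along which $\beta$ converges (we keep the name $\beta$ for the limit), $\ed_\beta(a)-\kappa\to e_0$, and $d^{-1}\sum_if_1(a_i)^2\delta_{a_i}\to\varpi$ weakly. Then
\[
\frac1d\sum_if_\la(a_i)-\kappa-\beta\la\ \longrightarrow\ \psi(\la):=(\la-1)\int\frac{1+a}{\la+a}\,\varpi(\dd a)-\beta\la
\]
locally uniformly on $(0,\infty)$. The function $\psi$ is analytic there, and $\psi\le e_0$.

By Lemma \ref{le:gordon}, $S^E-\kappa\ge-2$ with probability $1-o(1)$. Fix $z\ge3+1/\eps$. On this event the resolvent $R=(S^E-\kappa+z)^{-1}$ lies between $0$ and the identity, and so does the resolvent $R_i$ with the $i$th term of $S^E$ omitted. Extend both by zero on $E^\perp$, and put $s=\tr R/d$ and $q_i=\theta_i^\tp R_i\theta_i$. Since $R_i$ is independent of $\theta_i$ and $|\tr R-\tr R_i|\le1$, we have $\max_i|q_i-s|\le d^{-1/4}$ with probability $1-o(1)$. The Sherman--Morrison formula then gives
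\[
\beta=(z-\kappa)s+\frac1d\sum_i\frac{a_iq_i}{1+a_iq_i}
=zs+\frac{1-s}d\sum_if_1(a_i)^2\,\frac{1+a_i}{1/s+a_i}+o(1).
\]
The middle term on the right is at most $\beta-\eps$, so $s\ge\eps/(2z)$. Dividing by $s$, we get $z+\psi(1/s)\to0$ in probability.

By a diagonal argument, choose realizations such that this holds for all rational $z\ge3+1/\eps$, such that $S^E-\kappa\ge-2$, and such that only $o(d)$ eigenvalues are at most $\ed_\beta(a)+\eps$. Along a subsequence, $d^{-1}\sum_j\delta_{\mu_j(S^E)-\kappa}$ converges vaguely to a nonzero measure $\omega$ on $[e_0+\eps,\infty)$. The function $s(z)=\int(x+z)^{-1}\omega(\dd x)$ is positive and analytic for $z>-e_0-\eps$. So the identity $z+\psi(1/s(z))=0$ holds on this whole interval. At $z=-e_0-\eps/2$ it contradicts $\psi\le e_0$. This proves the claim.

Let $\chi$ equal $1$ on $[0,\sqrt{\ed_\beta(a)+\eps}]$, vanish beyond $\sqrt{\ed_\beta(a)+2\eps}$, and be linear in between. By the Hoffman--Wielandt inequality for singular values, $\sum_j\chi(\sqrt{\mu_j(S^E)})$ is $C\sqrt{Nd}$-Lipschitz in $\Theta$. Its median is at least $2cd$. So it is less than $cd$ with probability at most $Ce^{-c'd^2/N}$.
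\end{proof}

\begin{proposition}\label{pr:rmt}
For $b\in(0,1)$ there is $c>0$ such that for large $d$, with probability at least $1-e^{-d(\log d)^2}$, all $a\in[0,\infty)^n$ satisfy
\[
\mu_m(S(a))\ge\ed_1(a)-\frac{\max_ia_i}{\log d},\qquad \mu_{\lceil cd\rceil}(S(a))\le\ed_b(a).
\]
\end{proposition}

\begin{proof}
Rounding bounded weights down to multiples of $d^{-2}$ changes $S(a)$ by at most $N/d$ in norm, and leaves at most $\exp(Cd(\log d)^{12})$ weight vectors. We take union bounds over these.

For the first inequality we may assume $\max_i a_i=1$. The square root of the average of the $m$ lowest eigenvalues equals $m^{-1/2}\min_U\|D\Theta U\|_{\rm F}$, the minimum being over orthonormal $m$-frames. This is $m^{-1/2}$-Lipschitz in $\Theta$. By Lemma \ref{le:gordon} its median is at least $(\ed_1(a)-d^{-1/4})_+^{1/2}$. Apply concentration with deviation $1/(8\sqrt N\log d)$. Since $\ed_1(a)\le N$, we get $\mu_m\ge\ed_1(a)-1/(2\log d)$, except with probability $C\exp(-cd(\log d)^{16})$. This survives the union bound.

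For the second inequality let $\eps=(1-b)/8$ and $b'=1-4\eps$. If at most $b'd$ weights are positive, the kernel has dimension at least $4\eps d$ and we are done. Otherwise the supremum in $\ed_{b'}(a)$ is attained, and by scaling we may assume that it is attained at $\la=1$. Then
\[
\sum_if_1(a_i)^2=b'd,\qquad \ed_b(a)\ge\ed_{b'}(a)+4\eps .
\]
Call $i$ heavy if $a_i>1/\eps$. Let $(1-\beta)d$ be the number of heavy indices, $E$ the orthogonal complement of their vectors, and $\tilde a$ the remaining weights. For heavy $i$ and $\la\le1$ we have $f_\la(a_i)\ge(1-\eps)\la$. Hence $\sum_if_1(\tilde a_i)^2\le(\beta-2\eps)d$, and $\ed_\beta(\tilde a)\le\ed_{b'}(a)$ by the first claim of Lemma \ref{le:bulk}.

For each of the at most $2^n$ heavy sets and each rounded $\tilde a$, condition on the heavy vectors and apply Lemma \ref{le:bulk}. After a union bound, the compression of $S(a)$ to $E$ has $cd$ eigenvalues at most $\ed_\beta(\tilde a)+3\eps\le\ed_b(a)$. The min--max principle concludes the proof.
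\end{proof}

\section{Regular points and deformation of cycles}\label{se:reg}

Let $\Phi=\ph d$. With sums over the centers with $h_X(x)\le L$, define
\[
\nu_x=\frac1d\sum_X\delta_{h_X(x)},\qquad
S_x(w)=\frac1d\sum_Xw(h_X(x))\,(x-X)(x-X)^\tp,
\]
and let $M_x(u)=\int(u-h)_+\,\nu_x(\dd h)$. Fix $b\in(0,1)$. For each $d$ fix a $1$-Lipschitz function $U$ that vanishes on $[L,\infty)$ and satisfies
\begin{equation}\label{eq:U}
0\le U(h)\le3e^{-L/18}e^{-h/2-|h|/6}.
\end{equation}
Given $c_0>0$ and a sequence $\delta_d\to0$, call $x$ \emph{regular} if, for all bounded $w\ge0$,
\begin{align}
M_x(L)&\le(1+\delta_d)\ph e^L,\label{eq:R1}\\
\int U\,\dd\nu_x&\ge\ph\int U(h)e^h\,\dd h-\delta_d,\label{eq:R2}\\
\mu_m(S_x(w))&\ge\ed_1(\nu_x,w)-2\|w\|_\infty/\log d,\label{eq:R3}\\
\mu_{\lceil c_0d\rceil}(S_x(w))&\le\ed_b(\nu_x,w)+d^{-10}\|w\|_\infty.\label{eq:R4}
\end{align}
Let $\mathcal G$ be the set of $x$ such that every point within distance $20\sqrt d$ of $x$ is regular. We say that a set \emph{carries} a class in $H_j(\T)$ if the class comes from a continuous map of a finite $j$-dimensional simplicial complex into that set.

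\begin{proposition}\label{pr:reg}
There are $c_0=c_0(b)>0$ and $\delta_d\to0$ such that the following holds for large $d$. With probability tending to $1$ as $\ell\to\infty$, the set $\mathcal G\subset\T$ carries every class in $H_j(\T)$ for all $j<d$. In $\R^d$, the set $\mathcal G$ almost surely contains an unbounded path.
\end{proposition}

\begin{proof}
\emph{Step 1: one point.} Fix $y$. Its gaps form a Poisson process on $[-d/2,\infty)$. The mean number of gaps below $u$ is $\ph d(1+2u/d)^{d/2}\le\ph de^u$. The intensity is at most $\ph de^{u+1}$, and equals $\ph de^u(1+O(L^2/d))$ on $[-L,L]$. Each of the following fails with probability at most $\exp(-cd(\log d)^{19/18})$.

(a) At most $dN$ gaps are below $L+1$, and at most $d^{3/4}$ are below $-\sqrt d$. These are Poisson tail bounds.

(b) The bound \eqref{eq:R1} holds at $y$. Use $\log\E e^{rdM_y(L)}\le\ph de^Lr/(1-r)$ with $r=1/\log d$.

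(c) The bound \eqref{eq:R2} holds at $y$. Indeed, $\int U\dd\nu_y$ has mean $\ph\int Ue^h+o(1)$. Since $U\ge0$, it falls below its mean by $r$ with probability at most $\exp(-cdr^2/\int U^2e^h)$. By \eqref{eq:U}, $\int U^2e^h\le C(\log d)^{-10/9}$. Take $r=(\log d)^{-1/36}$.

(d) The conclusion of Proposition \ref{pr:rmt}, with $(1+b)/2$ in place of $b$, holds for the directions from $y$ to the centers with gap below $L+1$.

These events imply,after adjusting $\delta_d$, that every $x$ with $|x-y|\le d^{-20}$ is regular. The relevant gaps at $x$ and $y$ differ by at most $d^{-19}$, which gives \eqref{eq:R1} and \eqref{eq:R2}. Put $w_X=w(h_X(x))\mathbf 1_{h_X(x)\le L}$ and $a_X=(1+2h_X(y)/d)\,w_X$. Then $\|S_x(w)-S(a)\|\le d^{-10}\|w\|_\infty$. By (a),
\[
|\ed_1(a)-\ed_1(\nu_x,w)|\le\frac1d\sum_X|a_X-w_X|\le2d^{-1/4}\|w\|_\infty,
\]
and \eqref{eq:R3} follows. Also $f_\la(a_X)\le f_\la(w_X)+2\la(L+1)/d$. Hence $\ed_{(1+b)/2}(a)\le\ed_b(\nu_x,w)$, and \eqref{eq:R4} follows.

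\emph{Step 2: cubes.} Tile space by a grid of closed cubes with side between $20\sqrt d$ and $40\sqrt d$. Each has a $d^{-20}$-net with $e^{Cd\log d}$ points. Call a cube bad if one of (a)--(d) fails at a point of its net. This has probability $p\le e^{-d\log d}$, and pairwise disjoint cubes are independent. Let $\mathcal B$ be the union of the bad cubes and the cubes touching them. Its complement lies in $\mathcal G$.

Measure distances between cubes in the $\ell^\infty$ grid metric. A long connected piece of $\mathcal B$ yields a sequence of bad cubes with steps at most $3$. Start at the first cube, and repeatedly jump to the cube that follows the last one touching the current cube. This gives pairwise disjoint bad cubes with steps at most $4$. Such a sequence of length $n$ starts at a given cube with probability at most $(9^dp)^n\le2^{-n}$. So the diameters of the components of $\mathcal B$ have exponential tails.

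In $\R^d$, intersect $\mathcal B$ with a coordinate plane. Almost surely all components are bounded and only finitely many surround the origin. Hence the complement contains an unbounded path.

On the torus, with probability tending to $1$, every component of $\mathcal B$ has diameter less than $\ell/4$. The restriction $H^{d-j}(\T)\to H^{d-j}(\mathcal B)$ then vanishes for $j<d$. By duality this is the map $H_j(\T)\to H_j(\T,\T\setminus\mathcal B)$. Therefore $H_j(\T\setminus\mathcal B)\to H_j(\T)$ is onto.
\end{proof}

The next lemma is deterministic. It performs Hessian descent \cite{Su21} at all points of a cycle at once.

\begin{lemma}\label{le:def}
Let $z$ be a continuous map from a finite $j$-dimensional simplicial complex $\Sigma$ to $\T$ or $\R^d$. Let $\Omega$ be the closed $(\sqrt{2T}+1)$-neighborhood of $z(\Sigma)$. Let $\Psi(t,x)$ be defined for $t\in[0,T]$ and $x$ near $\Omega$, with $\Psi$, $\partial_t\Psi$, $\nabla\Psi$ and $\nabla^2\Psi$ continuous. Suppose that $\Psi(0,z)<0$ on $\Sigma$, and that
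\[
Q_\Psi:=\nabla^2\Psi+(\partial_t\Psi)I
\]
has at least $j+3$ nonpositive eigenvalues at each point of $[0,T]\times\Omega$ where $\Psi\le0$. Then there is a continuous $y:\Sigma\to\R^d$ with $|y|\le\sqrt{2T}+1$ and $\Psi(T,z+y)<0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $p\mapsto Q(p)$ be a continuous field of symmetric matrices on $\Sigma$, each with $j+1$ nonpositive eigenvalues, and let $\eta>0$. We first show that some continuous unit vector field $v$ satisfies $v^\tp Qv\le3\eta$. Take a piecewise linear $Q_1$ within $\eta$ of $Q$, and put $P=(2\eta-Q_1)_+$. Then $P$ is Lipschitz and has $j+1$ eigenvalues at least $\eta$. Covering $\Sigma$ by $O(r^{-j})$ balls of radius $r$, we see that the set of $\xi$ in the unit ball with $P(p)\xi=0$ for some $p$ has volume $O(r^{-j}r^{j+1})$. So it is null. For $\xi$ outside this set, $v=P\xi/|P\xi|$ works.

Now split $[0,T]$ into steps of length $\delta$, and start from $y=0$. Suppose that at time $t$ the points $x=z+y$ lie in $\Omega$ and satisfy $\Psi(t,x)\le0$. Apply the first paragraph to
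\[
Q=Q_\Psi+\delta^{-2}\big(\nabla\Psi\nabla\Psi^\tp+yy^\tp\big),
\]
a perturbation of $Q_\Psi$ of rank at most two. Since $Q_\Psi$ is bounded, we get $v^\tp Q_\Psi v\le3\eta$ and $|\nabla\Psi\cdot v|+|y\cdot v|=O(\delta)$. Replace $(t,y)$ by $(t+\delta,\,y+\sqrt{2\delta}\,v)$. By Taylor's formula, $\Psi$ increases by at most $3\eta\delta+o(\delta)$, and $|y|^2$ increases by $2\delta+o(\delta)$. The errors are uniform by compactness. If $\eta$ and then $\delta$ are small enough, the inductive hypothesis persists up to time $T$, with $\Psi<0$.
\end{proof}

The maps $z$ and $z+y$ are homotopic, so they carry the same classes. Note also that $d$ is fixed while $\delta\to0$. No uniform smoothness of $\Psi$ is needed.

\section{Proof of Theorems \ref{th:void} and \ref{th:main}}\label{se:proof}

In both parts we write $s=T-t$, and we use $\nabla h_X=x-X$ and $\nabla^2h_X=I$.

\subsection{Upper bound}

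\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Let $\ph>\ph_*$. Choose $\tau>0$ with $\ph e^{-\tau}>\ph_*$, and $\eta>0$ with $\inf_TE_T(\ph e^{-\tau})>4\eta$. Let $T=L/4$. There is a certificate on $[0,T]$ with
\[
\ph e^{-\tau}\int V(T,h)e^h\,\dd h\ge\int_0^T\la+4\eta .
\]
We modify it twice. First replace $V$ by $\int V(s,h+r)\varrho(r)\dd r$, where $\varrho\le2/\tau$ is a smooth probability density supported in $[0,\tau]$. Now $V''\le2/\tau$, and the integral above has shrunk by a factor of at most $e^{\tau}$. Next replace $V$ by $\Gamma(V)$ as in \eqref{eq:Gamma}, with $\Gamma(v)=0$ for $v\le e^{-4T}$ and $\Gamma(v)\ge v-2e^{-4T}$. By \eqref{eq:max} with $\beta=2$, the new function vanishes for $h\ge3T$, and the integral drops by at most $3e^{-T}$. To retain the bound on $V''$, we perform this truncation before the averaging; the losses are the same in either order. For large $d$ we obtain a certificate with
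\[
V''\le2/\tau,\qquad V=0\text{ for }h\ge3T,\qquad \ph\int V(T,h)e^h\,\dd h\ge\int_0^T\la+3\eta .
\]

By \eqref{eq:max} with $\beta=1/3$ and $\beta=2/3$, the function $U=V(T,\cdot)$ satisfies \eqref{eq:U}. Define regular points with this $U$ and $b=1/2$, and set
\[
\Psi(t,x)=\int_0^s\la+\frac{\eta s}T-\int V(s,h)\,\nu_x(\dd h).
\]
Let $x$ be regular. Then $\Psi(0,x)<0$ by \eqref{eq:R2}. By \eqref{eq:hj},
\[
-Q_\Psi=S_x(V'')+\Big(\int(V'-\partial_sV)\,\dd\nu_x+\la(s)+\frac\eta T\Big)I
\ \ge\ S_x(V'')-\Big(\ed_1(\nu_x,V'')-\frac\eta T\Big)I .
\]
Since $\eta/T>4/(\tau\log d)$ for large $d$, \eqref{eq:R3} shows that $Q_\Psi$ has at least $d-m+1$ negative eigenvalues.

Let $k\ge(\log d)^{30}$, so that $d-m+1\ge(d-k)+3$. By Proposition \ref{pr:reg} and Lemma \ref{le:def}, with probability tending to $1$ as $\ell\to\infty$, the set $\{\Psi(T,\cdot)<0\}$ carries all of $H_{d-k}(\T)$. On this set $\int V(0,h)\nu_x(\dd h)>0$, so some gap is negative. The set is therefore disjoint from $\mathcal V$. Every class in the image of $i_k$ thus has intersection number zero with all of $H_{d-k}(\T)$. By Poincar\'e duality, $i_k=0$.
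\end{proof}

\subsection{Lower bound}

When no good certificate exists, there is a barrier. The following lemma is proved in Appendix \ref{se:dual}.

\begin{lemma}\label{le:dual}
Let $\eta>0$ and suppose $E_{T_0}(\ph)\le\eta$. For each $R\ge1$ there is a smooth function $A(s,y)\ge0$ on $[0,\infty)\times\R$, convex and nondecreasing in $y$, with the following properties. We have $A(s,0)\le2\eta$ for all $s$, and $A(s,y)\ge\ph e^{y-s}$ for $s\ge T_0+1$. For all $s$ and all continuous $w\ge0$ supported in $[-R,R]$,
\begin{equation}\label{eq:A}
\ed_1(A''\dd y,w)\le-\int w\,\partial_sA\,\dd y .
\end{equation}
\end{lemma}

\begin{proposition}\label{pr:low}
Let $0<\ph<\ph_*$. There is $b<1$ such that the following holds for large $d$, with $\mathcal G$ defined by $b$ and $U=0$. For every continuous map $z$ from a finite complex $\Sigma$ of dimension at most $c_0d/5$ into $\mathcal G$, there is a continuous $y:\Sigma\to\R^d$ with $|y|\le20\sqrt d$ and $z+y\in\mathcal V$.
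\end{proposition}

\begin{proof}
Choose $\ph_1<\ph_*$, $b<1$ and $\eps\in(0,1/6)$ with $b\ph_1e^{-3\eps}>\ph$. Let $\eta>0$ be small in terms of $\eps$ and $c_0=c_0(b)$, and choose $T_0$ with $E_{T_0}(\ph_1)\le\eta$. These choices do not depend on $d$. Put $T=10d$, take $A$ from Lemma \ref{le:dual} with $\ph_1$ and $R=11d$, and define
\[
B(s,u)=b\,A(s,u+s-3\eps)+\eta\big(e^{2u-2s}+e^{u/2+s/4}\big).
\]
Both exponentials solve $B'-\partial_sB=B''$. Since $\ed_b(b\nu+\tilde\nu,w)\le b\,\ed_1(\nu,w)+\int w\,\dd\tilde\nu$, we get from \eqref{eq:A} that
\begin{equation}\label{eq:B}
\ed_b(B''\dd u,w)\le\int w\,(B'-\partial_sB)\,\dd u
\end{equation}
for $s\le T$ and continuous $w\ge0$ supported in $[-d/2,L]$. Also $B(s,3\eps-s)\le7\eta$.

Let $\Delta(u)=M_x(u)-B(s,u)$, and set
\begin{gather*}
G=\frac14\int_{-d}^L\Delta_+^4\,\dd u,\qquad
H=\sum_X\Big(1-\frac{h_X(x)+s}\eps\Big)_+^3,\\
\Psi(t,x)=\eta^{-4}G+H-\frac12-\frac t{2T}.
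\end{gather*}
The term $G$ keeps the distribution of gaps near or below the barrier. The term $H$ controls individual gaps. We check the hypotheses of Lemma \ref{le:def}.

\emph{Step 1: boundary values.} Let $x$ be regular. We have $\Delta<0$ on $[-d,-d/2]$. By \eqref{eq:R1} we also have $\Delta(L)<0$ for large $d$. Indeed, $B(s,L)\ge b\ph_1e^{L-3\eps}$ if $s\ge T_0+1$, and $B(s,L)\ge\eta e^{2L-2T_0-2}$ otherwise. Hence $w=\Delta_+^3\mathbf 1_{[-d,L]}$ is continuous and supported in $(-d/2,L)$, with $\|w\|_\infty\le N^3$.

At $s=T$ we have $H=0$, and $B\ge\eta e^{2d}$ on $[-d/2,L]$, so $G=0$. Thus $\Psi(0,x)<0$. At the other end, $\Psi(T,x)<0$ forces $H<1$, and hence $x\in\mathcal V$.

\emph{Step 2: the main term.} We have $\nabla M_x(u)=-d^{-1}\sum_{h_X<u}(x-X)$. Differentiating twice shows that $G$ has the required smoothness, and that
\[
Q_G=S_x(w)+Z-\Big(\int w\,(M_x'-\partial_sB)\,\dd u\Big)I,\qquad
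Z=3\int_{-d}^L\Delta_+^2\,\nabla M_x\nabla M_x^\tp\,\dd u .
\]
Since $\int w\Delta'\dd u=0$, we may replace $M_x'$ by $B'$. Next, $\Delta''=\nu_x-B''\dd u$, and $f_\la(w)$ is a nondecreasing function of $\Delta$. Integration by parts gives
\[
\int f_\la(w)\,\dd\nu_x-\int f_\la(w)B''\,\dd u=-\int\big(f_\la(w)\big)'\Delta'\,\dd u\le0 .
\]
So $\ed_b(\nu_x,w)\le\ed_b(B''\dd u,w)$. By \eqref{eq:R4} and \eqref{eq:B}, the quadratic form $Q_G-Z$ is at most $d^{-9}$ on the unit vectors of a subspace of dimension at least $c_0d$.

\emph{Step 3: the term $Z$.} Suppose from now on that $\Psi(t,x)\le0$. Then $G\le\eta^4$, so $\int_{-d}^L\Delta_+^2\le C\sqrt d$.

The argument of Step 1 has room to spare. It gives $B(s,L-c)>M_x(L)$ for some $c>0$, so $\Delta<0$ on $[L-c,L]$. Only centers with gap below $L-c$ enter $Z$, and there are at most $dM_x(L)/c\le dN$ of them. Order these centers by gap. Cut them into at most $c_0d/4$ consecutive blocks, each with at most $CN$ centers, such that the integral of $\Delta_+^2$ between the smallest and largest gap of each block is at most $C/\sqrt d$.

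For $v\in\R^d$ put $v_X=(x-X)\cdot v$. Suppose that the $v_X$ sum to zero over each block. Then $\sum_{h_X<u}v_X$ vanishes unless $u$ lies in the range of a block, and in that case its square is at most $CN$ times the sum of $v_X^2$ over that block. Therefore
\[
v^\tp Zv\le CNd^{-5/2}\sum_Xv_X^2 .
\]
The form $\sum_Xv_X^2$ has trace at most $2Nd^2$, so it is at most $CNd|v|^2$ on a subspace of codimension at most $c_0d/4$. Altogether, $v^\tp Zv\le CN^2d^{-3/2}|v|^2$ on a subspace of codimension at most $c_0d/2$.

\emph{Step 4: the term $H$.} The scalar part of $\nabla^2H$ cancels $\partial_tH$. So $Q_H$ vanishes on the vectors orthogonal to all $x-X$ with $h_X<\eps-s$. The number of these centers is at most $dM_x(2\eps-s)/\eps$. If $M_x(2\eps-s)>0$, the interval $[2\eps-s,3\eps-s]$ lies in $[-d,L]$, and on it $\Delta\ge M_x(2\eps-s)-7\eta$. Since $G\le\eta^4$, this gives
\[
M_x(2\eps-s)\le\big(7+(4/\eps)^{1/4}\big)\eta .
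\]
For small $\eta$, there are therefore at most $c_0d/100$ such centers.

Intersecting the subspaces of Steps 2--4 leaves dimension at least $0.49\,c_0d$. On the unit vectors of the intersection,
\[
v^\tp Q_\Psi v\le\eta^{-4}\big(d^{-9}+CN^2d^{-3/2}\big)-\frac1{20d}<0 .
\]
Since $\sqrt{2T}+1<20\sqrt d$, all points near $\Omega$ are regular, and Lemma \ref{le:def} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:void} and \ref{th:main}(i)]
Let $\ph<\ph_*$. By Propositions \ref{pr:reg} and \ref{pr:low}, with probability tending to $1$ as $\ell\to\infty$, the set $\mathcal V$ carries all of $H_k(\T)$ for $k\le c_0d/5$. This is Theorem \ref{th:main}(i).

In $\R^d$, apply Proposition \ref{pr:low} to longer and longer initial segments of an unbounded path in $\mathcal G$. We get paths in $\mathcal V$ that start in one ball and reach arbitrarily far. The part of $\mathcal V$ in that ball is semialgebraic, so it has finitely many components. Hence $\mathcal V$ almost surely has an unbounded component. As $\mathcal V$ is open and stationary, the origin lies in such a component with positive probability. With Proposition \ref{pr:num}, this proves Theorem \ref{th:void}.
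\end{proof}

\appendix

\section{Proof of Lemma \ref{le:dual}}\label{se:dual}

Write $T=T_0$ and $R_1=R+2$. In terms of $W(s,y)=V(s,y-s)$, the inequality in \eqref{eq:hj} reads $\partial_sW\le f_\la(W'')$, and the value of a certificate is
\[
J=\ph\int W(T,y)e^{y-T}\,\dd y-\int_0^T\la .
\]
Consider all pairs $(w,\la)$ with $0\le w\in C_c^\infty([0,T]\times(-R_1,R_1))$ and $\la>0$ continuous. Put $W(s,y)=\int w(s,u)(u-y)_+\dd u$ and $\omega(y)=1+y_-$. The functions
\[
P=\frac{\partial_sW-f_\la(w)}{\omega},\qquad P_0=\frac{W(0,y)-y_-}{\omega}
\]
extend continuously to $[0,T]\times Y$ and $Y$, where $Y=[-\infty,R_1]$. Let $\eps\ge0$ be the larger of their maxima.

We claim that $J\le\eta+C_1\eps$, with $C_1$ independent of $(w,\la)$. Take a smooth convex $\psi$ with $y_-\le\psi\le\omega$ and $\psi=0$ on $[1,\infty)$. Put
\[
\widetilde W=W+\eps(T-s)\psi-\eps(1+T+s),\qquad q=1+\eps(1+T).
\]
Then $\partial_s\widetilde W\le f_\la(w)\le f_\la(\widetilde W'')$, $\widetilde W(0,y)\le qy_-$, and $\widetilde W\le0$ for $y\ge R_1$. For $y\le-R_1$ we get $\widetilde W(s,y)\le qy_-$, so the convex function $\widetilde W$ is $q$-Lipschitz. Let $\Gamma$ be as in \eqref{eq:Gamma}, vanishing on $(-\infty,0]$ and uniformly close to the positive part. Then $(\Gamma(\widetilde W)/q,\la/q)$ corresponds to a certificate, so its value is at most $\eta$. This proves the claim.

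Let $(\pi,\pi_0)$ range over the pairs of positive measures on $[0,T]\times Y$ and $Y$ with total mass at most $C_1$. This set is convex and weakly compact. The function $J-\int P\,\dd\pi-\int P_0\,\dd\pi_0$ is concave in $(w,\la)$, and its minimum over the measures is at most $\eta$. By the minimax theorem \cite{Si58}, a single pair of measures makes it at most $\eta$ for all $(w,\la)$. Define
\[
A(\dd s,u)=\int\frac{(u-y)_+}{\omega(y)}\,\pi(\dd s,\dd y),\qquad A_0(u)=\int\frac{(u-y)_+}{\omega(y)}\,\pi_0(\dd y),
\]
where the integrand equals $1$ at $y=-\infty$. Both are convex and nondecreasing in $u$. Scaling $(w,\la)$ to $0$ gives $A_0(0)\le\eta$. Scaling it to infinity gives
\[
\iint\big(f_\la(w)A''-A\,\partial_sw\big)+\ph\int w(T,u)e^{u-T}\dd u-\int w(0,u)A_0(u)\,\dd u\le\int_0^T\la .
\]

Extend $A$ by $\ph e^{u-s}$ for $s>T$, and by the heat flow $e^{|s|\partial_u^2}A_0$ for $s<0$. In both regions $-\partial_sA=A''$. Since $f_\la(w)\le w$, integration by parts in $s$ absorbs the boundary terms, and
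\begin{equation}\label{eq:weak}
\iint_{\R^2}\big(f_\la(w)A''-A\,\partial_sw\big)\le\int_\R\la
\end{equation}
for all $0\le w\in C_c^\infty(\R\times(-R_1,R_1))$ and continuous $\la\ge0$, where $f_0=0$.

Let $A^\tau$ be the convolution of $A$ with a product of even mollifiers supported in $[-\tau,\tau]$, with $\tau<1$. By the joint concavity of $f$, it satisfies \eqref{eq:weak} for $w$ supported in $|u|<R+1$. Testing with $\alpha(s)w(u)$ and $\alpha(s)\la$ for arbitrary $\alpha\ge0$ gives \eqref{eq:A}. Jensen's inequality gives $A^\tau\ge\ph e^{u-s}$ for $s\ge T+1$. Finally, \eqref{eq:A} implies $\partial_sA^\tau(s,0)\le0$ for all real $s$. So for $s\ge0$ we have $A^\tau(s,0)\le A^\tau(-2\tau,0)$, which tends to $A_0(0)\le\eta$ as $\tau\to0$. Thus $A^\tau$ has all the required properties for small $\tau$.\qed

\section{Zeros of the mean Euler characteristic}\label{se:euler}

Let $a_j=\Gamma(1+j/2)/j!$, where $\Gamma$ now denotes the gamma function, and put
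\[
g(\zeta)=\sum_{j\ge1}(-1)^{j-1}a_j\zeta^j,\qquad
F(\zeta)=\zeta g'(\zeta)=2\zeta\int_0^\infty x^2e^{-x^2-\zeta x}\,\dd x .
\]

\begin{lemma}\label{le:F}
We have $\operatorname{Im}F>0$ in the upper half of the unit disc, and $F(1)>1/3.15$.
\end{lemma}

\begin{proof}
Ten terms of the alternating series give $F(1)>0.318$. For the first claim it suffices, by the minimum principle, to take $\zeta=e^{i\vartheta}$ with $0<\vartheta<\pi$. Let $c=\cos\vartheta$ and $k=\vartheta/\sin\vartheta$. Let $X$ have density proportional to $x^2e^{-x^2-cx}$ on $(0,\infty)$, and mean $\bar x$. We must show that $\E\sin(\vartheta(1-X/k))>0$.

The function $\sin(\vartheta(1-x/k))$ is at least $(1-x/k)\sin\vartheta$ for $x\le k$, and at least $\vartheta(1-x/k)$ for $x\ge k$. Integration by parts gives $2\E X^2=3-c\bar x$. Using $(x-k)_+\le x^2/(4k)$, we find
\[
\frac k{\sin\vartheta}\,\E\sin(\vartheta(1-X/k))\ge k-\bar x-(k-1)\E(X-k)_+\ge k-\bar x-\frac{(k-1)(3-c\bar x)}{8k}.
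\]
The right side strictly decreases in $\bar x$. From $2\bar x^2<3-c\bar x$ we get $\bar x<(5-c)/4$. Substitute this value, and use the Cusa--Huygens inequality $k\ge3/(2+c)$, which gives $1-c\le(k-1)(2+c)$. The right side is then strictly larger than
\[
(k-1)\Big[\frac{2-c}4-\frac{(2+c)(12-5c+c^2)}{96}\Big]=\frac{(k-1)(1-c)(24-2c+c^2)}{96}\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:euler}]
Let $\kappa_j$ be the volume of the unit ball in $\R^j$. Miles' formula for isotropic Boolean models \cite[Section 9.1]{SW08}, applied to balls, says that $\bar\chi_d(\Phi)$ is a nonzero multiple of the coefficient of $z^d$ in
\[
\exp\Big(-\Phi\sum_{j=1}^d\frac{\kappa_{d-j}}{\kappa_d\,\kappa_j\,j!}\,z^j\Big).
\]
After rescaling $z$, this function becomes $e^{\Phi g_d(\zeta)}$, where
\[
g_d(\zeta)=\sum_{j=1}^d(-1)^{j-1}q_ja_j\zeta^j,\qquad
q_j=\frac{\Gamma(1+d/2)}{\Gamma(1+(d-j)/2)\,(d/2)^{j/2}}=1+O(j^2/d).
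\]
In particular $|g_d-g|\le C|\zeta|/d$ for $|\zeta|\le2$.

Let $\Phi=\ph d$ with $\ph\ge3.15$. By Lemma \ref{le:F}, $F'>0$ on $[0,1)$, and there is $r\in(0,1)$ with $\ph F(r)=1$. It satisfies $r\le C/\ph$. By Cauchy's formula on $|\zeta|=r$, the coefficient of $\zeta^d$ is a positive multiple of
\[
\int_{-\pi}^\pi e^{d\,p(\vartheta)}\,\alpha_d(\vartheta)\,\dd\vartheta,\qquad
p(\vartheta)=\ph\big(g(re^{i\vartheta})-g(r)\big)-i\vartheta,
\]
where $\alpha_d(0)=1$ and $\alpha_d$ is uniformly bounded and Lipschitz. We have $p(0)=p'(0)=0$ and $p''(0)=-\ph rF'(r)<0$. Moreover $\operatorname{Re}p$ is even, and its derivative on $(0,\pi)$ is $-\ph\operatorname{Im}F(re^{i\vartheta})<0$. By Laplace's method the integral is positive for large $d$. This is uniform in $\ph\ge3.15$, because as $\ph\to\infty$ the phase converges smoothly to $e^{i\vartheta}-1-i\vartheta$, which has the same properties.
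\end{proof}

\begin{remark}
The function $F$ also occurs in the replica theory of jamming. The number $1/\max_{r>0}F(r)\approx3.13$ is half of the one-step threshold $6.26$ computed for hard spheres in \cite{PZ10}.
\end{remark}

\end{document}
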